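\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{stmaryrd}
\usepackage{cite}

\newcommand{\Fth}{F_{\mathrm{th}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Exact exponents for pinned charge density waves\\ in two and three dimensions}
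\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We determine the critical behavior below threshold of the
  Fukuyama-Lee-Rice model of a charge density wave on $\Z^d$,
  $d \leq 3$, with a piecewise parabolic potential and independent
  uniform phases.  The results hold at every pinning strength, and
  also for the toy model of Kaspar and Mungan.  The threshold force
  $\Fth$ is an explicit average over the uniform spanning forest.  As
  the force $F$ is raised from a flat initial state, the polarization
  is of order $(\Fth - F)^{-(4-d)/d}$.  It reaches this order in boxes
  of side $(\Fth - F)^{-2/d}$, and the threshold of a periodic sample
  of side $L$ fluctuates by $L^{-d/2}$.  These are the exponents
  $\gamma = 4/d$ and $\nu = 2/d$ predicted by Narayan and Middleton.
  The upper and lower bounds match up to constant factors.
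\end{abstract}

\section{Introduction}\label{sec:intro}

We study a lattice of particles joined by springs.  Each particle sits
in its own randomly shifted copy of a periodic potential, and all are
pulled by a common force $F$.  This is the Fukuyama-Lee-Rice model
\cite{FL,LR} of a charge density wave (CDW), and the basic example of
an elastic medium with periodic disorder.  Below a \emph{threshold
force} $\Fth$ the medium advances a finite distance and stops; the
mean advance is the \emph{polarization} $P(F)$.  Above the threshold
it slides.

Fisher \cite{Fisher} proposed that the threshold is a critical point.
For its pinned side, in dimensions $d<4$, Narayan and Middleton
\cite{NM} predicted a correlation length and a polarization
\begin{equation}\label{eqn:prediction}
  \xi \sim (\Fth - F)^{-\nu}, \qquad P \sim (\Fth - F)^{1-\gamma},
  \qquad \nu = \frac{2}{d}, \quad \gamma = \frac{4}{d}.
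\end{equation}
These values follow if the total pinning force of a region fluctuates
like the square root of its volume.  The difficulty is that this must
hold in the state selected by the dynamics, where the force on each
particle depends on phases arbitrarily far away.  The support for
\eqref{eqn:prediction} includes:
\begin{itemize}
\item renormalization group arguments \cite{NF,NM} and simulations
  \cite{MF,NM};
\item the inequality $\nu \geq 2/d$ for finite-size correlation
  lengths in a broad class of disordered systems \cite{CCFS}; and
\item rigorous critical growth rates for the divisible sandpile and
  the parking process \cite{BP1,BP2}, where the square-root
  fluctuations are supplied by independent initial masses.
\end{itemize}

Kaspar and Mungan \cite{KMShort,KM} truncated the one-dimensional
model to a \emph{toy model}, found its threshold state explicitly, and
described the evolution between the two thresholds.  For a flat
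initial state they observed \eqref{eqn:prediction} numerically; see
also \cite{IKM}.  They left open both the analysis of that evolution
and the passage to higher dimensions.

In this article we prove \eqref{eqn:prediction} for $d=1,2,3$, for the
untruncated model of \cite{KM} at any pinning strength as well as for
the toy model.  Precisely, Theorems \ref{thm:main} and \ref{thm:fss}
give
\[
  P(F) \asymp (\Fth - F)^{-(4-d)/d}
\]
in infinite volume, and $\nu = 2/d$ in the sense of finite-size
scaling.  The main cases are $d=2$ and $d=3$, where no explicit
threshold state is available.

The proof combines several known ideas with one new estimate.  Uniform
phases absorb any deterministic deformation of the medium; this is the
statistical tilt symmetry \cite{SVBO}.  It makes certain auxiliary
states uniformly distributed over the recurrent states of a continuous
sandpile \cite{Dhar,Gabrielov}, which we encode by spanning trees
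using the burning rule of \cite{MD} in the form given by \cite{CLB}.
The new estimate is a square-root bound on the fluctuations of these
states.  Its three-dimensional case uses a net construction in the
manner of Schramm \cite{Schramm}.  We then compare the driven medium
with the auxiliary states by touching it with paraboloids, much as in
the homogenization of nonlinear elliptic equations \cite{CSW}.

Section \ref{sec:prelim} defines the model and its observables.
Section \ref{sec:burning} introduces the auxiliary states and their
description by trees, and Section \ref{sec:stats} bounds their
fluctuations.  The threshold and the exponents appear in Section
\ref{sec:threshold}.  All proofs are collected in Section
\ref{sec:proofs}, and Section \ref{sec:conclusion} lists what remains
open.

\section{Preliminaries}\label{sec:prelim}

Fix $d \in \{1,2,3\}$.  The formal Hamiltonian is
\[
  \mathcal{H}(y) = \frac12 \sum_{\langle x,x'\rangle} (y_x - y_{x'})^2
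  + \sum_{x \in \Z^d} \bigl[V(y_x - \alpha_x) - F y_x\bigr],
  \qquad V(t) = \frac{\lambda}{2}(t - \llbracket t \rrbracket)^2 .
\]
The first sum is over nearest neighbors, $\llbracket t \rrbracket$ is
the integer nearest to $t$, $\lambda>0$, and the phases $\alpha_x$ are
independent and uniform on $(-\frac12,\frac12)$.

If particle $x$ occupies well number $m_x \in \Z$, put $u_x = m_x +
\alpha_x$.  We call $u$ a \emph{configuration}, and write $u \equiv
\alpha$ for equality modulo one.  Force balance reads $(\lambda -
\Delta) y = \lambda u + F$, so the \emph{well coordinates} are
\begin{equation}\label{eqn:L}
  y - u = \cL u + F/\lambda, \qquad
  \cL u(x) = \sum_{z \neq 0} w(z)\,(u_{x+z} - u_x),
\end{equation}
where $w(z) = \lambda(\lambda - \Delta)^{-1}(0,z)$.  The toy model
keeps only nearest neighbors: $w(z) = \eta$ on unit vectors and $w(z)
= 0$ otherwise.  In the proofs we use only that
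\[
  0 \leq w(z) = w(-z) \leq Ce^{-c|z|}, \qquad
  w(z) > 0 \text{ on unit vectors}.
\]
Put $W = \sum_{z\ne0} w(z)$.  In the untruncated model $W<1$.

A particle stays in its well while its coordinate is at most
$\frac12$.  We therefore call $u$ \emph{stable} at $x$, at level $h$,
if
\[
  \cL u(x) \leq h, \qquad h = \tfrac12 - F/\lambda .
\]
The \emph{initial state} is a configuration $u^0$, which may depend on
$\alpha$ in any way, such that
\begin{equation}\label{eqn:initial}
  \sup_x \bbE |u^0_x|^p < \infty \quad \text{for every } p.
\end{equation}
The main example is the flat state $m = 0$.

\begin{algorithm}[relaxation in a finite set $\Lambda$]\label{alg:relax}
  Start from $u^0$.  While some $x \in \Lambda$ is unstable, choose
  such an $x$ and increase $u_x$ by one.  Call the result $u^\Lambda$.
\end{algorithm}

\begin{lemma}[no passing]\label{lem:nopassing}
  Algorithm \ref{alg:relax} terminates, and $u^\Lambda \leq v$ for
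  every configuration $v \geq u^0$ that is stable on $\Lambda$.
\end{lemma}

This is the usual monotonicity of CDW dynamics \cite{MF,KM}.  It shows
that $u^\Lambda$ does not depend on the order of the jumps, increases
with $\Lambda$ and $F$, and is also reached by raising the force
slowly to $F$.  Let $u^F$ be its limit, possibly infinite, as $\Lambda
\uparrow \Z^d$.  We ask:
\begin{itemize}
\item For which $F$ is $u^F$ finite?
\item How large is $P(F) = \bbE[u^F_0 - u^0_0]$?  For the flat state
  this is the spatial average of the number of jumps.
\item How do finite systems behave?  We write $P_L(F) =
  \bbE[u^\Lambda_0 - u^0_0]$ for $\Lambda = [-L,L]^d$.  For phases of
  period $L$ we define, as in \cite{KM},
  \[
    \Fth(L) = \lambda\Bigl(\tfrac12 - \inf_u \max_x \cL u(x)\Bigr),
  \]
  the infimum being over configurations of period $L$.
\end{itemize}

Throughout,
\[
  \zeta = (4-d)/2, \qquad \text{so that} \qquad \zeta - 2 = -d/2 .
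\]
We write $|x|$ for the maximum norm, $B(x,r)$ for its balls, $\|x\|$
for the Euclidean norm, and $\|X\|_p$ for the $L^p$ norm of a random
variable, with $p\ge2$.  Positive constants $c,C$ depend on $d$, $w$,
the moments in \eqref{eqn:initial}, and any parameters fixed in the
context.  The notation $\asymp$ means that the ratio lies between two
such constants.

\section{The burning algorithm}\label{sec:burning}

Consider a finite connected network with vertex set $\cV \cup
\{\partial\}$ and conductances $w_e$.  We call $\partial$ the
\emph{sink}.  Let $\sD$ be the positive definite Laplacian on
functions vanishing at $\partial$, and $G = \sD^{-1}$.  Write
$w(x,A^c)$ for the total conductance from $x$ to the complement of
$A$, which includes $\partial$.  Define
\[
  \cS = \bigl\{\sigma \in [0,\infty)^{\cV} : \text{each nonempty } A
  \subset \cV \text{ has an } x \text{ with } \sigma_x < w(x,A^c)\bigr\}.
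\]
One should think of $\sigma_x$ as the margin by which $x$ is stable.
Up to reflection, $\cS$ is the recurrent set of \cite{Gabrielov}.

\begin{lemma}\label{lem:uniform}
  Let $s$ be deterministic, and let $(\alpha'_x)_{x\in\cV}$ be
  independent and uniform modulo one.  There is a least $v \equiv
  \alpha'$ with $\sigma = s + \sD v \geq 0$.  It is the only $v \equiv
  \alpha'$ with $\sigma \in \cS$, and $\sigma$ is uniformly
  distributed on $\cS$.
\end{lemma}

To describe this distribution, fix a total order on the edges.

\begin{algorithm}[burning]\label{alg:burn}
  Given $\sigma \geq 0$, start with only $\partial$ burnt and all
  counters $c_x = 0$.
  \begin{itemize}
  \item[(B1)] Take the smallest unexamined edge $e$ from a burnt
    vertex to an unburnt vertex $x$.  Stop if there is none.
  \item[(B2)] If $\sigma_x < c_x + w_e$, burn $x$ and add $e$ to $T$.
    Otherwise add $w_e$ to $c_x$.  Return to (B1).
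  \end{itemize}
\end{algorithm}

For a spanning tree $T$, let $\pi_x$ be its path from $x$ to
$\partial$, and $e(x)$ the first edge of that path.  Orient $e(x)$ so
that its head is $x$.  An edge $e \notin T$ closes a cycle $\cC_e$,
whose vertex nearest to $\partial$ in $T$ is its \emph{apex}.  Call
$e$ \emph{active} if it is the largest edge of $\cC_e$, and
\emph{passive} otherwise.  To orient a passive edge $e$, delete the
largest edge of $\cC_e$ and direct the remaining path away from the
apex.

\begin{proposition}\label{prop:tree}
  Let $T$ be a spanning tree chosen with probability proportional to
  $\prod_{e \in T} w_e$, and let $U_x$ be independent uniform
  $[0,1)$ variables, independent of $T$.  Then
  \begin{equation}\label{eqn:tree}
    \sigma_x = U_x\, w_{e(x)} + \sum_{e \text{ passive with head } x} w_e
  \end{equation}
  is uniform on $\cS$, whichever order is used.
\end{proposition}

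Our main network $\Gamma_n$ has $\cV = (\Z/n\Z)^d$.  Distinct $x,y \in
\cV$ are joined by a \emph{lattice edge} of conductance $\sum_{z} w(y
- x + nz)$, if this is positive, and each $x$ is joined to $\partial$
by a \emph{sink edge} of conductance $n^{-2}$.  Thus $\sD = n^{-2} -
\cL$ on periodic functions.  For $\sigma$ uniform on $\cS$, the mean
$h_n = \bbE \sigma_x$ does not depend on $x$.  Put
\begin{equation}\label{eqn:phi}
  \phi = G(\sigma - h_n), \qquad \text{so that} \qquad
  \cL\phi = h_n + n^{-2}\phi - \sigma ,
\end{equation}
and extend $\phi$ periodically to $\Z^d$.  This field can be attached
to any deterministic profile, and then serves as a barrier from either
side.

\begin{lemma}[comparison]\label{lem:compare}
  Let $B \subset \Z^d$ be a cube of side $n$, and $\psi$ a
  deterministic function of polynomial growth.  One can realize $\phi$
  as a function of $\alpha$ so that $\psi + \phi \equiv \alpha$ on
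  $B$.  Then:
  \begin{itemize}
  \item[(i)] $\cL \phi \leq h_n + n^{-2}\phi$ everywhere.
  \item[(ii)] Suppose $u \equiv \alpha$ on $B_0 \subset B$, and $f = u
    - \psi - \phi$ has $\min_{B_0} f \leq \inf_{B_0^c} f - 1$.  Then
    at some $x \in B_0$,
    \[
      \cL u(x) > \cL\psi(x) + h_n + n^{-2}(\phi_x - 1).
    \]
  \end{itemize}
\end{lemma}

\section{Statistical results}\label{sec:stats}

This section concerns $\Gamma_n$, and all bounds are uniform in $n$.
Distances and diameters are measured on the torus.

Identify $\cV$ with $[0,n)^d$, and partition it into dyadic cubes at
each scale $t = 2^j$, truncating the cubes where necessary.  Order the
lattice edges by the side of the smallest dyadic cube containing both
endpoints, breaking ties arbitrarily, and put the sink edges last.
This order has two consequences:
\begin{itemize}
\item The cycle of an active lattice edge avoids $\partial$.
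\item If that cycle has diameter at least $t$, then the edge joins two
  different dyadic cubes of side $t$.
\end{itemize}

A \emph{bump at scale $r$}, for $1 \leq r \leq n$, is a function
$g:\cV \to [0,1]$ supported in a ball $B(o,r)$, with Lipschitz
constant at most $1/r$.  For a lattice edge $e$, let $g(e)$ be the
average of $g$ over its endpoints.  If $e$ has head $e^+$ and tail
$e^-$, let $dg(e) = g(e^+) - g(e^-)$.  Summing \eqref{eqn:tree} gives
\begin{equation}\label{eqn:decomp}
  \langle g,\sigma\rangle = \sum_e w_e\, g(e) + X - \tfrac12 Y - A
  + \tfrac12 S + O(r^{d-2}).
\end{equation}
Here all sums are over lattice edges, the error comes from the sink
edges, and
\begin{align*}
  X &= \sum_{e \in T} (U_{e^+} - \tfrac12)\, w_e\, g(e^+), &
  Y &= \sum_{e \in T} w_e\, g(e), \\
  A &= \sum_{e \text{ active}} w_e\, g(e), &
  S &= \sum_{e \text{ passive}} w_e\, dg(e)
  + \frac12 \sum_{e \in T} w_e\, dg(e).
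\end{align*}

The terms $X$ and $Y$ are elementary.  The term $A$ is nonlocal but
increasing in $T$, so negative association reduces it to an estimate
in a single cube.  For a dyadic cube $Q$ of side $t \leq n$, let
$N(Q)$ be the total conductance of the active lattice edges that have
an endpoint in $Q$ and a cycle of diameter at least $t$.  These edges
leave $Q$, so $N(Q) \leq Ct^{d-1}$.

\begin{lemma}\label{lem:active}
  For each $p$ there is $\delta_p>0$ such that $\|N(Q)\|_p \leq C_p\,
  t^{d/2 - \delta_p}$.  For $d=3$, also $\bbE N(Q) \leq C_\delta\,
  t^{1+\delta}$ for every $\delta>0$.
\end{lemma}

The term $S$ depends on the direction to the sink and is not monotone.
It is always $O(r^{d-1})$, which is enough for $d \leq 2$.  For $d=3$
we need a cancellation.  It comes from the fact that the edges of a
given cycle contribute with equal weights, so that their increments
$dg$ telescope.

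\begin{lemma}\label{lem:flux}
  For $d = 3$, $\|S - \bbE S\|_p \leq C_p\, r^{3/2}$.
\end{lemma}

Together these give the square-root law, and from it the size of
$\phi$.

\begin{proposition}\label{prop:bump}
  For each bump $g$ at scale $r$, $\|\langle g, \sigma - h_n
  \rangle\|_p \leq C_p\, r^{d/2}$.
\end{proposition}

\begin{theorem}\label{thm:sup}
  For each $p$, $\bigl\| \max_x |\phi_x| \bigr\|_p \leq C_p\, n^{\zeta}$.
\end{theorem}

\section{The approach to threshold}\label{sec:threshold}

We first identify the threshold.  Consider the uniform spanning forest
of $\Z^d$ with conductances $w$ \cite{LP}, and let $D(z)$ be the
number of edges on its path from $0$ to $z$.  If there is no such
path, read $D/(1+D)$ as $1$.

\begin{proposition}\label{prop:hc}
  We have $|h_n - h_c| \leq Cn^{-d/2}$, where
  \begin{equation}\label{eqn:hc}
    h_c = \frac12 \sum_{z \neq 0} w(z)\, \bbE\,\frac{D(z)}{1 + D(z)} .
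  \end{equation}
\end{proposition}

Define
\[
  \Fth = \lambda(\tfrac12 - h_c), \qquad
  \eps = h - h_c = (\Fth - F)/\lambda, \qquad \xi = \eps^{-2/d},
\]
with $\xi = \infty$ when $\eps=0$.

\begin{theorem}\label{thm:main}
  Let $d \leq 3$, and let the initial state satisfy
  \eqref{eqn:initial}.
  \begin{itemize}
  \item[(i)] If $F \geq \Fth$, then almost surely $u^F$ is infinite at
    every site.
  \item[(ii)] If $F < \Fth$, then almost surely $u^F$ is finite and
    stable.  For $0<\eps \leq 1$ and all $p$,
    \[
      \sup_x \|u^F_x - u^0_x\|_p \leq C_p\, \xi^\zeta .
    \]
  \item[(iii)] For small $\eps>0$, $\bbP(u^F_0 - u^0_0 \geq
    c\,\xi^\zeta) \geq c$.
  \end{itemize}
  In particular, $P(F) \asymp (\Fth - F)^{-(4-d)/d}$ as $F \uparrow
  \Fth$.
\end{theorem}

The polarization thus diverges with power $3$, $1$ and $1/3$ in
dimensions one, two and three.  The length $\xi$ governs finite
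systems.

\begin{theorem}\label{thm:fss}
  Let $d \leq 3$.
  \begin{itemize}
  \item[(i)] If $F \leq \Fth$ and $\min(L,\xi)$ is large, then $P_L(F)
    \asymp \min(L,\xi)^\zeta$.
  \item[(ii)] For all $p$, $\|\Fth(L) - \Fth\|_p \leq C_p \lambda
    L^{-d/2}$.  For large $L$, each of the events $\pm(\Fth(L) - \Fth)
    \geq \lambda L^{-d/2}$ has probability at least $c$.
  \end{itemize}
\end{theorem}

\begin{remark}
  In the untruncated model $h_c \leq W/2 < \frac12$, so $\Fth>0$
  however weak the pinning.  For the toy chain $D(\pm1)=1$, and $\Fth
  = \frac{\lambda}{2}(1-\eta)$, the value reported in \cite{KM}.

  On the square lattice an edge $e$ is in the tree with probability
  $\frac12$.  The known limit $\frac18$ per vertex for the ratio of
  spanning unicycles to spanning trees \cite{PPR,KW,LevinePeres} says
  that $\bbE[|\cC_e|^{-1}; e \notin T] = \frac1{16}$.  The planar toy
  model therefore has
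  \[
    \Fth = \lambda\bigl(\tfrac12 - \tfrac{11}{8}\eta\bigr).
  \]
  This corresponds to the stationary sandpile density $17/8$.
  Thresholds of sandpiles need not equal the stationary density
  \cite{FLW}, although they do in a suitable limit \cite{Levine}.
  Here the uniform phases force the equality.
\end{remark}

\begin{remark}
  Algorithm \ref{alg:relax} allows only forward jumps, and for small
  $\lambda$ the flat state may have well coordinates below $-\frac12$.
  To obtain a true static initial state for the untruncated model,
  relax the flat state at $F=0$, first forward and then backward.
  Since $W<1$, a jump across one edge of a well pushes no particle
  across the opposite edge.  By Theorem \ref{thm:main}(ii) and its
  mirror image, the result satisfies \eqref{eqn:initial}.  The
  theorems apply to it, and raising the force then causes only forward
  jumps.
\end{remark}

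\section{Proofs}\label{sec:proofs}

We prove the statements in the order given, inserting auxiliary facts
where they are first needed.  For a finite set $\Lambda$, let
$\chi_\Lambda$ solve $-\cL\chi_\Lambda = 1$ on $\Lambda$ and vanish
elsewhere.  It is the mean exit time of the walk with generator $\cL$.
For $\Lambda = [-L,L]^d$ we have $0 \leq \chi_\Lambda \leq CL^2$ and
$\chi_\Lambda(0) \geq cL^2$.

\begin{proof}[Lemma \ref{lem:nopassing}]
  If the current configuration has $u \leq v$ and $u_x = v_x$ at some
  $x \in \Lambda$, then $\cL u(x) \leq \cL v(x) \leq h$.  So $x$
  cannot jump, and $u \leq v$ persists.  Rounding $u^0 +
  M\chi_\Lambda$ up to a configuration gives an admissible $v$ when
  $M$ is large, which bounds the number of jumps.
\end{proof}

\begin{proof}[Lemma \ref{lem:uniform}]
  The set of $v \equiv \alpha'$ with $s + \sD v \geq 0$ contains a
  rounding of a large multiple of $G\mathbf{1}$.  It is bounded below
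  by $-Gs$ and closed under minima, so it has a least element $v$.
  Subtracting $\mathbf{1}_A$ from $v$ lowers $\sigma_x$ by $w(x,A^c)$
  for $x \in A$, and does not lower it elsewhere.  Minimality
  therefore gives $\sigma \in \cS$.

  If $v'$ is another element and $A$ is the set where $v' - v$ is
  largest, then $\sigma'_x \geq \sigma_x + w(x,A^c)$ on $A$, so
  $\sigma' \notin \cS$.  Hence $G(\cS - s)$ is a fundamental domain
  for $\Z^{\cV}$, and $v$ is uniform on it.
\end{proof}

\begin{proof}[Proposition \ref{prop:tree}]
  Algorithm \ref{alg:burn} leaves some vertex unburnt exactly when a
  nonempty $A$ has $\sigma_x \geq w(x,A^c)$ for all $x\in A$.  On
  $\cS$ it therefore produces a spanning tree.  The tree $T$
  determines the whole run, including the final counters $c_x$.  The
  $\sigma$ producing $T$ form the box $\prod_x [c_x, c_x + w_{e(x)})$,
  of volume $\prod_{e\in T} w_e$.

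  It remains to find the counters.  Let $e = xy \notin T$, and let
  $e^*$ be the largest edge of $\cC_e$.  If $e = e^*$, then whenever
  $e$ is eligible in (B1), so is a smaller tree edge of $\cC_e$.  Thus
  $e$ is never examined.

  Otherwise suppose $e^*$ lies on the branch from the apex to $y$.
  When $e^*$ is examined, $y$ is unburnt and no smaller edge is
  eligible.  So the branch to $x$ has burnt, and $e$ has already been
  added to $c_y$.  The vertex $y$ is the head of $e$.
\end{proof}

\begin{proof}[Lemma \ref{lem:compare}]
  Identify $B$ with the torus and apply Lemma \ref{lem:uniform} with
  $s = h_n$ and $\alpha' = \alpha - \psi$.  Part (i) is
  \eqref{eqn:phi} with $\sigma \geq 0$.

  For (ii), let $A \subset B_0$ be the set of minimizers of $f$.  Off
  $A$, the function $f$ exceeds its minimum by at least one.  Thus for
  $x \in A$,
  \[
    \cL f(x) \geq \sum_{y \in \Z^d \setminus A} w(y - x)
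    \geq w(x,A^c) - n^{-2},
  \]
  where $w(x,A^c)$ is computed in $\Gamma_n$.  Choose $x\in A$ with
  $\sigma_x < w(x,A^c)$ and use \eqref{eqn:phi}.
\end{proof}

The proofs for Section \ref{sec:stats} use three standard tools.

\emph{Spanning trees} \cite{Wilson,LP}.  Wilson's algorithm builds $T$
from loop-erased random walks, started in any order and stopped on the
tree built so far.  Conditioned to contain a subtree $K \ni \partial$,
$T$ is the weighted spanning tree of the network with $K$ contracted.
Also $\bbP(e \in T)$ is $w_e$ times the effective resistance across
$e$.  For a lattice edge of length $|e|$ this gives
\begin{equation}\label{eqn:edge}
  \bbP(e \in T) \leq Cw_e|e| .
\end{equation}
For a sink edge at $x$ the probability is $n^{-2}G(x,x)$.

\emph{Negative association.}  Increasing functions of disjoint sets of
edges of $T$ are negatively correlated \cite{FM,Lyons}.  By
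\cite{Shao}, the mean of a convex function of a sum of negatively
associated variables is at most its value for independent copies.

Suppose that $Z_i \geq 0$ are increasing functions of edge sets, each
of which meets a bounded number of the others.  Split them into
boundedly many classes with disjoint edge sets.  The
Marcinkiewicz-Zygmund and Rosenthal inequalities then give
\begin{align}
  \Bigl\|\sum (Z_i - \bbE Z_i)\Bigr\|_p
  &\leq C_p \Bigl(\sum \|Z_i\|_p^2\Bigr)^{1/2}, \label{eqn:NA1} \\
  \Bigl\|\sum Z_i\Bigr\|_p
  &\leq C_p \Bigl(b + \sum \bbE Z_i\Bigr)
  \quad \text{if all } Z_i \leq b. \label{eqn:NA2}
\end{align}
Both also hold conditionally on $K \subset T$.

\emph{Random walk.}  We use the walk that crosses each edge $e$ at
rate $w_e$ and stops at $\partial$.  By the local limit theorem and
moment bounds \cite{LL}, its kernel satisfies, for $\tau \leq 4n^2$,
\begin{equation}\label{eqn:heat}
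  \begin{aligned}
    p_\tau(x,y) &\leq C(1+\tau)^{-d/2}
    \Bigl(1 + \frac{|x-y|^2}{1+\tau}\Bigr)^{-d}, \\
    p_\tau(x,y) &\geq c\,\tau^{-d/2} \quad
    \text{if } \tau \geq 1,\ |x-y| \leq 4\sqrt{\tau}.
  \end{aligned}
\end{equation}
Its maximal displacement by time $\tau \geq 1$ has $L^p$ norm at most
$C_p\sqrt\tau$.  It follows that $G \geq cn^{2-d}$ everywhere, and
that $G(x,x)$ is $O(n)$ for $d=1$ and $O(\log n)$ for $d=2$.

For $d=3$ we have $G(x,y) \leq C/(1+|x-y|)$.  A cube of side $t$ has
capacity at most $Ct$, so it is hit from distance $\rho$ with
probability at most $Ct/(t+\rho)$.

Finally, consider the time spent in a set before a fixed deadline.
The probability of hitting the set by that deadline is at least the
mean of this time, divided by its largest mean from a starting point
in the set.  We call this the \emph{occupation bound}.

For $d=3$ we condition on a sparse part of the tree.  We say that an
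event holds \emph{with overwhelming probability} (w.o.p.) if it fails
with probability $O(r^{-k})$ for every $k$.  Bounded $r$ can always be
absorbed in the constants.  The constant $C$ in an exponent $C\delta$
is absolute.

\begin{lemma}[skeleton]\label{lem:skeleton}
  Let $d=3$, $0<\theta<1$, $0<\delta<\theta/10$, $r \leq n$ and $\ell
  = r^\theta$.  Fix $o \in \cV$.  There is a deterministic set $\cN$,
  within distance $\ell$ of every point of $B(o,10r)$, such that $K =
  \bigcup_{z \in \cN} \pi_z$ has the following properties w.o.p.
  \begin{itemize}
  \item[(a)] For each $y \in B(o,8r)$, the path $\pi_y$ reaches $K$
    without visiting a lattice vertex outside $B(y,\ell)$.
  \item[(b)] For dyadic $t \leq 2r$, the number $M_t$ of dyadic cubes
    of side $t$ meeting $K \cap B(o,4r)$ satisfies $t^2M_t \leq
    r^{3+C\delta}/\ell$.
  \item[(c)] Given a cube $Q \subset B(o,r)$, the number $M'_t$ of
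    these cubes within distance $3t$ of a face of $Q$ satisfies $tM'_t
    \leq r^{2+C\delta}/\ell$.
  \end{itemize}
\end{lemma}

\begin{proof}
  Put $s = \ell r^{-4\delta}$ and $\rho = sr^\delta$.  Let $\cN$ be a
  maximal $s$-separated subset of $B(o,10r)$.  By \eqref{eqn:edge},
  w.o.p.\ every lattice edge of $T$ meeting $B(o,10r)$ has length at
  most $r^\delta$.

  Call $z \in \cN$ \emph{short} if all lattice vertices of $\pi_z$ lie
  in $B(z,s/3)$.  These balls are disjoint.  In Wilson's algorithm, if
  the preceding starting points were short, $z$ can be short only if
  its walk jumps to $\partial$ from $B(z,s/3)$.  This has probability
  at most $Cs^2/n^2 \leq \frac12$.  A ball of radius $\rho$ centered
  in $B(o,9r)$ contains at least $cr^{3\delta}$ points of $\cN$.  So
  w.o.p.\ each such ball contains one that is not short.

  The path of such a point $z$ contains vertices $x_1,\dots,x_J \in
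  B(z,s/3)$ with $J \geq csr^{-\delta}$ and $|x_i - x_j| \geq
  |i-j|r^\delta$.  A walk started within $\rho$ of $z$ spends mean
  time at least $cJ/\rho$ on them before time $2\rho^2$.  From any
  $x_i$ the mean is at most $\sum_j G(x_i,x_j) \leq C$.  By the
  occupation bound, the walk hits them with probability at least
  $cr^{-2\delta}$.

  Fix $y \in B(o,8r)$.  First generate $K_y$, the union of the $\pi_z$
  with $z \in \cN \cap B(y,\ell)$.  Then run the walk from $y$ for
  $\lceil r^{3\delta}\rceil$ periods of length $2\rho^2$.  The total
  time is $O(\ell^2r^{-3\delta})$, so w.o.p.\ the walk stays within
  $\ell/2$ of $y$.  In each period that it starts there, it hits $K_y$
  with probability at least $cr^{-2\delta}$.  A union bound over $y$
  proves (a), even with $K_y$ in place of $K$.

  We claim next that w.o.p.
  \begin{equation}\label{eqn:cover}
    K \cap B(o,4r) \subset \bigcup_{z \in \cN} \pi_z \cap B(z,4\ell).
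  \end{equation}
  Suppose $x \in \pi_z \cap B(o,4r)$ and $|x - z|>4\ell$.  Before
  reaching $x$, the path $\pi_z$ visits some $y$ with $2\ell < |x-y|
  \leq 3\ell$.  The path $\pi_y$ joins $K_y$ within $B(y,\ell)$, hence
  before $x$.  So $x \in K_y$, which proves the claim.

  Let $t \leq \ell$.  From any starting point, the mean number of
  cubes of side $t$ that meet $B(z,4\ell)$ and are visited by the walk
  is at most $C(\ell/t)^2$.  Counting only cubes within $3t$ of a
  given plane, it is at most $C\ell/t$.  By the strong Markov property
  these counts have exponential tails on the scale of their bounds.
  W.o.p.\ they exceed the bounds by at most a factor $r^\delta$.

  The path $\pi_z$ is distributed as a subset of the range of a walk
  from $z$.  The set $\cN$ has at most $r^{C\delta}(r/\ell)^3$ points,
  of which at most $r^{C\delta}(r/\ell)^2$ lie within $10\ell$ of a
  face of $Q$.  With \eqref{eqn:cover} this proves (b) and (c) for $t
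  \leq \ell$.  For $t>\ell$ it suffices to count all cubes.
\end{proof}

In the setting of Lemma \ref{lem:skeleton}, call a lattice edge
\emph{local} if its length is at most $\ell$ and both endpoints have
the property in (a).  Let $R$ be the total conductance of the nonlocal
edges with an endpoint in $B(o,r)$.  Since $R \leq Cr^3$ always, (a)
and the decay of $w$ give $\|R\|_p \leq C_p$.

An \emph{ear} of $K$ is a self-avoiding path, possibly closed, that
uses no edge of $K$ and meets $K$ exactly at its ends.  If it contains
$\partial$ we regard its diameter as infinite.  For $e \notin T$, the
cycle $\cC_e$ is either disjoint from $K$, or consists of one ear and
the path in $K$ joining its ends.  For local $e$, the cycle in the
first case has diameter at most $3\ell$.  So does the set of lattice
vertices of the ear in the second case.

\begin{lemma}[ears]\label{lem:ears}
  Let $d=3$.  For an ear $\cP$ and an edge $e \in \cP$, the
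  \emph{mass} $\mu_K(\cP) = w_e\,\bbP(\cP - e \subset T \mid K)$ does
  not depend on $e$.  For $1\le t \leq 2n$, the ears of diameter at
  least $t$ that meet a given ball of radius $t$ have total mass at
  most $Ct$.
\end{lemma}

\begin{proof}
  The mass is $\prod_{e' \in \cP} w_{e'}$ times the ratio of the
  spanning tree partition functions with $K \cup \cP$ and with $K$
  contracted.  This does not involve $e$.

  Take $e = aa'$ to be the first edge of $\cP$.  By Wilson's
  algorithm, the mass is $w_e$ times the probability that the walk
  from $a'$, stopped on $K$, has loop erasure $\cP - e$.  So the mass
  of the ears meeting disjoint sets $B \not\ni \partial$ and $B'$ is
  at most the total weight of the excursions from $K$ that visit $B$
  and later $B'$.

  Cut such an excursion at the first time it has done so, and at its
  last visit $x$ to $B$ before that time.  By reversibility, the
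  initial pieces ending at $x$ have total weight at most the total
  conductance at $x$.  Summing over $x$ bounds the mass by the
  effective conductance between $B$ and $B'$.

  Let $B$ be a ball of radius $t/8$, and let $B'$ consist of
  $\partial$ and the vertices at distance at least $t/4$ from $B$.  A
  Lipschitz test function bounds the conductance by $C(t + n^{-2}t^3)
  \leq Ct$.  Boundedly many such $B$ cover the given ball.
\end{proof}

\begin{proof}[Lemma \ref{lem:active}]
  For $d=1$ we have $N(Q) \leq C$, which suffices.

  \emph{Case $d=2$.}  Let $x,y$ be at distance at most $t^{1/4}$.  We
  claim that for some $\delta>0$,
  \begin{equation}\label{eqn:twoarm}
    \bbP\bigl(\pi_y \text{ reaches distance $t/4$ from $y$ before or on joining }
    \pi_x\bigr) \leq Ct^{-\delta},
  \end{equation}
  where only lattice vertices count for the distance.

  Except with probability $O(t^{-1/3})$, no vertex of $B(x,t^{3/4})$
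  has in $T$ a sink edge or an edge longer than $t^{1/4}$.  Then, for
  each $\rho \in [t^{1/2},t^{3/4}]$, the path $\pi_x$ contains $J
  \asymp \rho t^{-1/4}$ vertices $x_j \in B(x,\rho)$ with $|x_i - x_j|
  \geq |i-j|t^{1/4}$.  By \eqref{eqn:heat}, a walk started in
  $B(x,2\rho)$ spends mean time at least $cJ$ on them before time
  $2\rho^2$.  From any $x_i$ the mean is at most
  \[
    C\sum_j \log\frac{4\rho}{1 + |x_i - x_j|} \leq C(\log\rho + J) \leq CJ.
  \]
  So the walk hits $\pi_x$ by time $2\rho^2$ with probability at least
  $c$.  For a large constant $M$, it does so before leaving
  $B(x,M\rho)$ with probability at least $c/2$.

  Apply this to the walk from $y$ at the successive radii $\rho =
  M^kt^{1/2} \leq t^{3/4}$.  A jump longer than $t^{1/2}$ before
  leaving $B(y,t/4)$ has probability smaller than any power of $t$.
  Without such a jump, the walk lands in $B(x,2M\rho)$ on leaving
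  $B(x,M\rho)$.  There are at least $c\log t$ radii, and
  \eqref{eqn:twoarm} follows.

  If $\cC_{xy}$ avoids $\partial$ and has diameter at least $t$, then
  the event in \eqref{eqn:twoarm} occurs, possibly with $x$ and $y$
  exchanged.  Edges longer than $t^{1/4}$ have negligible total
  conductance.  Hence $\bbE N(Q) \leq Ct^{1-\delta}$.  Since $N(Q)
  \leq Ct$, we get $\|N(Q)\|_p \leq Ct^{1-\delta/p}$.

  \emph{Case $d=3$.}  Apply Lemma \ref{lem:skeleton} with $r=t$ and $o
  \in Q$.  Let $N'$ be the part of $N(Q)$ due to local edges, so that
  $0 \leq N(Q) - N' \leq R$.  Since $t>3\ell$ for large $t$, the cycle
  of an edge $e$ counted in $N'$ meets $K$.  Thus, given $K$,
  \[
    N' = \sum_{\cP} w_{e}\, \mathbf{1}(\cP - e \subset T).
  \]
  The sum is over a family, determined by $K$, of ears $\cP$ of
  diameter at most $3\ell$.  Here $e$ is the largest edge of $\cP$,
  and it leaves $Q$.

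  If $t' \leq \diam\cP < 2t'$ with $t'$ dyadic, then $\cP$ meets one
  of the cubes counted by $M'_{t'}$.  Lemmas \ref{lem:ears} and
  \ref{lem:skeleton}(c) give, w.o.p.,
  \[
    \bbE[N' \mid K] \leq C\sum_{t'} t'M'_{t'} \leq t^{2+C\delta}/\ell .
  \]
  Recall that $N' \leq Ct^2$ always.  Taking $\theta$ near $1$ and
  $\delta$ small proves the bound on $\bbE N(Q)$.

  Now take $\theta = 3/5$.  Partition $Q$ into cubes of side about
  $\ell$, and group the terms of $N'$ by the cube containing the
  endpoint of $e$ in $Q$.  Each group is an increasing function of the
  edges within $3\ell$ of its cube.  It is at most $C\ell^2$, because
  its edges $e$ leave $Q$.  By \eqref{eqn:NA2}, applied conditionally
  on $K$,
  \[
    \|N(Q)\|_p \leq C_p\bigl(\ell^2 + t^{2+C\delta}/\ell\bigr)
    \leq C_p\, t^{7/5+C\delta}.
  \]
  For small $\delta$ the exponent is less than $3/2$.
\end{proof}

\begin{proof}[Lemma \ref{lem:flux}]
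  Apply Lemma \ref{lem:skeleton} with $\ell = r^{3/5}$ and the center
  $o$ of the bump.  Put
  \[
    \mathcal{M} = r^{-1}\sum_{t \leq 2r} t^2M_t ,
  \]
  summing over dyadic $t$.  W.o.p.\ $\mathcal{M} \leq
  r^{7/5+C\delta}$, and always $\mathcal{M} \leq Cr^2$.  We show that
  $S$ is close to $\bbE[S \mid K]$, and that the latter is close to a
  constant.

  \emph{Fluctuations given $K$.}  Let $S'$ be the part of $S$ due to
  local edges, so that $|S - S'| \leq R$.  Given $K$, the status and
  orientation of a local edge are determined by the paths from its
  endpoints to $K$.  The event that it is local, with a given status
  and orientation, is a union of events that specified nearby paths
  lie in $T$.  It is therefore increasing.

  Group the edges into $O((r/\ell)^3)$ cubes of side about $\ell$, and
  separate the positive and negative terms.  This writes $S'$ as a
  difference of two sums of the kind in \eqref{eqn:NA1}, with terms at
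  most $C\ell^3/r$.  Hence
  \begin{equation}\label{eqn:givenK}
    \|S - \bbE[S \mid K]\|_p \leq C_p (r/\ell)^{3/2}\ell^3/r + C_p
    \leq C_p\, r^{7/5}.
  \end{equation}
  The conditional mean has three parts, which we treat in turn.

  \emph{Tree edges.}  Let $G_K$ be the Green function with $K$ as
  sink, and let $\rho(x)$ be the distance from $x$ to $K \setminus
  \{\partial\}$.  For $x \notin K$, a last-exit decomposition gives
  \[
    \bbP(e(x) = xy \mid K) = w_{xy}\bigl(G_K(x,x) - G_K(y,x)\bigr).
  \]
  The unconditional probability is the same expression with $G$.  Also
  \[
    0 \leq G(y,x) - G_K(y,x) \leq \max_{z \in K \setminus \{\partial\}} G(z,x)
    \leq \frac{C}{1+\rho(x)} .
  \]
  So the two probabilities differ by at most $C/(1+\rho(x))$, and this
  is trivially true for $x \in K$ too.  In $B(o,2r)$ we have $\rho
  \leq \ell$, and at most $Ct^3M_t$ vertices have $\rho(x)<t$.  The
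  tree edges thus contribute a deterministic amount, up to an error
  \[
    C + \frac{C}{r}\sum_{x \in B(o,2r)} \frac{1}{1+\rho(x)}
    \leq C + C\mathcal{M}.
  \]

  \emph{Ears.}  Fix an ear $\cP$.  For every $e \in \cP$, on the event
  $\cP - e \subset T$ the cycle $\cC_e$ is the same, and so are its
  apex and its largest edge $e^*$.  By Lemma \ref{lem:ears}, the ear
  contributes
  \[
    \mu_K(\cP) \sum_{e \in \cP,\ e \neq e^*} dg(e),
  \]
  the sum being over lattice edges.  The apex lies in $K$, so these
  edges form at most two directed paths.  The sum telescopes and is at
  most $C\min(1,\diam\cP/r)$ in absolute value.  It vanishes unless
  $\cP$ meets $B(o,r)$.

  Among ears meeting $B(o,r)$, those of diameter at least $r$ have
  mass at most $Cr$.  Those with diameter in $[t,2t)$, $t<r$, have
  mass at most $CtM_t$.  The total contribution of the ears is
  therefore $O(r + \mathcal{M})$.

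  \emph{Cycles disjoint from $K$.}  Those of diameter greater than
  $3\ell$ come from nonlocal edges, and contribute at most $\bbE[R
  \mid K]$.  For any other such cycle $\cC$, with $a \in \cC$ and $e
  \in \cC$, set
  \[
    \mu_K(\cC,a) = w_e\,\bbP(\cC - e \subset T,\ \text{apex } a \mid K).
  \]
  Sum over the edge by which the tree leaves $\cC$ at $a$.  The
  matrix-tree theorem and Wilson's algorithm give
  \begin{equation}\label{eqn:cyclemass}
    \mu_K(\cC,a) = \Bigl(\prod_{e' \in \cC} w_{e'}\Bigr) \det (G_K)_{\cC}
    \sum_y w_{ay}\, \bbP_y(\text{hit $K$ before $\cC$}),
  \end{equation}
  where the subscript $\cC$ denotes restriction to the vertices of
  $\cC$.  This does not depend on $e$.  So the pair $(\cC,a)$
  contributes $\mu_K(\cC,a)s(\cC,a)$, where $s(\cC,a)$ is a
  deterministic telescoping sum with $|s(\cC,a)| \leq 2\diam\cC/r$.

  Define $\mu(\cC,a)$ by \eqref{eqn:cyclemass} with $K =
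  \{\partial\}$, and let $\mu(\cC) = \sum_a \mu(\cC,a)$.  We compare
  the contribution of the cycles with the constant $\sum
  \mu(\cC,a)s(\cC,a)$, summed over all lattice cycles of diameter at
  most $3\ell$.  Put
  \[
    \vartheta = \det(G_K)_\cC / \det G_\cC ,
  \]
  with $\vartheta=0$ and $\mu_K(\cC,a)=0$ if $\cC$ meets $K$.  Formula
  \eqref{eqn:cyclemass} gives $\mu_K(\cC,a) \geq \vartheta\,
  \mu(\cC,a)$.  Negative association gives $\sum_a \mu_K(\cC,a) \leq
  \mu(\cC)$.  Hence
  \begin{equation}\label{eqn:TV}
    \sum_a |\mu_K(\cC,a) - \mu(\cC,a)| \leq 2(1-\vartheta)\mu(\cC).
  \end{equation}

  Suppose $t \leq \diam\cC < 2t$, and let $\rho = \max(t,\dist(\cC,K
  \setminus \{\partial\}))$.  We claim
  \begin{equation}\label{eqn:theta}
    1 - \vartheta \leq Cr^{3\delta}\, t/\rho .
  \end{equation}
  We may assume $\rho > tr^{3\delta}$.  Write $H_K$ and $H_\cC$ for
  the hitting distributions of the walk.  Then $(G_K)_\cC = (I -
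  \Pi)G_\cC$, where
  \[
    \Pi(x,x') = \sum_{z \in K \setminus \{\partial\}} H_K(x,z)H_\cC(z,x').
  \]
  As $0 \leq G_K \leq G$ in the sense of quadratic forms, the
  eigenvalues of $\Pi$ lie in $[0,1]$.  Therefore
  \[
    1 - \vartheta \leq \tr\Pi
    \leq \frac{Ct}{\rho} \sum_z \max_{x \in \cC} H_K(x,z).
  \]
  Run the walk from $x \in \cC$ until time $\tau = \rho^2
  r^{-2\delta}$.  W.o.p.\ it moves less than $\rho/2$.  By
  \eqref{eqn:heat},
  \[
    H_K(x,z) \leq C\tau^{-3/2} \sum_{y :\, \dist(y,\cC) \leq \rho} H_K(y,z)
    + E(x,z),
  \]
  where $E\ge0$ and $\sum_{x,z} E(x,z)$ is smaller than any power of
  $r$.  Summing over $z$ gives at most $C\rho^3\tau^{-3/2} + 1 \leq
  Cr^{3\delta}$, which proves \eqref{eqn:theta}.

  Finally, $\mu(\cC)$ is the conductance of the largest edge of $\cC$
  times the probability that this edge is active with cycle $\cC$.  By
  Lemma \ref{lem:active}, the cycles with diameter in $[t,2t)$ that
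  meet a given cube of side $t$ have $\sum\mu(\cC) \leq
  Ct^{1+\delta}$.

  Fix dyadic $t \leq \rho' \leq 3\ell$.  The cycles that meet $B(o,r)$
  and have $\rho \in [\rho',2\rho')$ lie in at most
  $CM_{\rho'}(\rho'/t)^3$ cubes of side $t$.  By \eqref{eqn:TV} and
  \eqref{eqn:theta}, the total error from the cycles is at most
  \[
    Cr^{4\delta} \sum_{t \leq \rho'} M_{\rho'}
    \Bigl(\frac{\rho'}{t}\Bigr)^3 \cdot t \cdot \frac{t}{\rho'} \cdot \frac{t}{r}
    \leq Cr^{5\delta}\mathcal{M}.
  \]

  Thus $\bbE[S \mid K]$ is within $C_p r^{7/5+C\delta}$ of a constant
  in $L^p$.  Take $\delta$ small and use \eqref{eqn:givenK}.
\end{proof}

\begin{proof}[Proposition \ref{prop:bump}]
  We bound each term of \eqref{eqn:decomp} about its mean.  Given $T$,
  $X$ is a sum of $O(r^d)$ independent, centered, bounded variables.
  For $Y$, assign each contributing edge to an endpoint in $B(o,r)$
  and use \eqref{eqn:NA1}.  For $S$, use $|S| \leq Cr^{d-1}$ if $d
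  \leq 2$, and Lemma \ref{lem:flux} if $d=3$.  All three bounds are
  $C_pr^{d/2}$, and the error $O(r^{d-2})$ is no larger.

  For $A$, write $e^*$ for the largest edge of a lattice cycle $\cC$,
  so that
  \[
    A = \sum_{\cC} w_{e^*}\, g(e^*)\, \mathbf{1}(\cC - e^* \subset T).
  \]
  Let $t_0$ be the largest dyadic number not exceeding $r$.  The
  cycles of diameter at least $t_0$ contribute at most a bounded
  number of terms $N(Q)$ at scale $t_0$.

  For dyadic $t<t_0$, take the cycles with diameter in $[t,2t)$, and
  group them by a dyadic cube $Q$ of side $t$ that contains an
  endpoint of $e^*$ in $B(o,r)$.  Each group is increasing, depends on
  the edges within $2t$ of $Q$, and is at most $N(Q)$.  By
  \eqref{eqn:NA1} and Lemma \ref{lem:active},
  \[
    \|A - \bbE A\|_p \leq C_p \sum_{t \leq t_0} (r/t)^{d/2}\, t^{d/2-\delta_p}
    \leq C_p\, r^{d/2}. \qedhere
  \]
\end{proof}

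\begin{proof}[Theorem \ref{thm:sup}]
  The Fourier multiplier of $G$ is $(n^{-2} + \omega(k))^{-1}$, where
  $\omega(k) = \sum_z w(z)(1 - \cos k\cdot z)$ is smooth and
  comparable to $|k|^2$ on $[-\pi,\pi]^d$.  Use a smooth dyadic
  partition of unity in $k$, whose last piece covers $|k| \leq C/n$.
  Integrating by parts and periodizing, we get $G = \sum_r G_r$ over
  dyadic $r \leq n$, with
  \[
    |\nabla^j G_r(x)| \leq Cr^{2-d-j}(1 + |x|/r)^{-d-1}, \qquad j = 0,1,2.
  \]
  A Lipschitz partition of unity then writes $G_r$ and $r\nabla G_r$
  as linear combinations of bumps at scale $r$, with coefficients of
  absolute sum at most $Cr^{2-d}$.  Proposition \ref{prop:bump} shows
  that $\phi_r = G_r(\sigma - h_n)$ satisfies
  \[
    \|\phi_r(x)\|_p + r\|\nabla\phi_r(x)\|_p \leq C_p\, r^\zeta .
  \]
  For $p>d$, the discrete Morrey inequality on a cube $Q$ of side $r$
  reads
  \[
    \max_Q |f|^p \leq C_p\, r^{-d}\sum_Q \bigl(|f|^p + r^p|\nabla f|^p\bigr).
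  \]
  Summing over cubes gives $\|\max|\phi_r|\|_p \leq
  C_p(n/r)^{d/p}r^\zeta$.  For $p>d/\zeta$ the sum over $r$ is at most
  $C_pn^\zeta$, and smaller $p$ follow.
\end{proof}

From now on $\kappa = \sum_z w(z)\|z\|^2$, so that $\cL\|x\|^2 =
\kappa$.

\begin{proof}[Proposition \ref{prop:hc}]
  Let $\frac12 \leq n'/n \leq 2$, and take cubes $B,B'$ of these sides
  centered at the origin, up to rounding.  Use Lemma \ref{lem:compare}
  to construct $\phi$ on $B$ with $\psi = 0$, and $\phi'$ on $B'$ with
  $\psi' = Mn^{\zeta-2}\|x\|^2$.  By Theorem \ref{thm:sup}, with
  positive probability both fields are bounded by $C n^\zeta$, where
  $C$ does not depend on $M$.

  On that event, for a large constant $M$, the function $u = \psi' +
  \phi'$ satisfies the hypothesis of Lemma \ref{lem:compare}(ii) with
  $B_0 = B \cap B'$.  The two parts of that lemma give, at some $x$,
  \[
    h_n - Cn^{\zeta-2} < \cL u(x) \leq h_{n'} + (\kappa M + C)n^{\zeta-2}.
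  \]
  By symmetry $|h_n - h_{n'}| \leq Cn^{-d/2}$.  Summing over doublings
  shows that $h_n$ converges at the stated rate.

  To find the limit, average \eqref{eqn:tree} over a uniformly random
  order of the lattice edges, keeping the sink edges last.  Let $D$ be
  the tree distance between the endpoints of a lattice edge $e$, taken
  infinite if the path uses $\partial$.  If $e \notin T$, it is
  passive with probability $D/(1+D)$.  If $e \in T$, then $D=1$ and
  $e$ contributes $w_e/2$ on average.  So $h_n$ is given by the
  analogue of \eqref{eqn:hc} on $\Gamma_n$, up to $O(n^{-2})$.

  The probability that $T$ contains a given finite set of lattice
  edges is a determinant of transfer currents \cite{LP}.  These are
  Riemann sums for the Fourier integrals giving the transfer currents
  of $\Z^d$, so the probabilities converge.  By \eqref{eqn:edge}, long
  edges near the origin are uniformly unlikely.  Hence $\bbP(D=k)$
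  converges for each $k$.  Since $1/(1+k) \to 0$, formula
  \eqref{eqn:hc} follows.
\end{proof}

The lower bounds use the variables $U_x$ in \eqref{eqn:tree}, through
a change of measure like that of \cite{CCFS}.  Besides $\Gamma_n$ we
need the network on $\Lambda = [-L,L]^d$, with $n = 2L+1$, in which
the complement of $\Lambda$ is contracted to the sink and parallel
edges are merged.  In this network $G\mathbf{1} = \chi_\Lambda$.

\begin{lemma}[tilting]\label{lem:tilt}
  Let $\sigma$ be uniform on $\cS$ in either network.  Let $\Phi_n$ be
  one of the following, plus a deterministic constant:
  $(G\sigma)(0)$ on $\Lambda$, or $\min G\sigma$ or $\min(-G\sigma)$
  on $\Gamma_n$.  Suppose the negative part of $n^{-\zeta}\Phi_n$ is
  tight.  Then for each $k$ there is $c_k>0$ with $\bbP(\Phi_n \geq
  kn^\zeta) \geq c_k$ for all large $n$.
\end{lemma}

\begin{proof}
  First, $\bbE w_{e(x)} \geq c$ uniformly.  Indeed \eqref{eqn:edge}
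  holds in both networks; on $\Lambda$ it also holds for sink edges,
  with length the distance to $\Lambda^c$.  By exponential decay, the
  probability that $w_{e(x)}<w_0$ is at most $C\sqrt{w_0} + C/n$.

  Let $t = Mn^{-d/2} \leq 1$ and replace each $U_x$ by $U'_x =
  U_x^{1/(1+t)}$.  In the third case apply this to $1 - U_x$ instead.
  Then $|U'_x - U_x|$ is at most $t$ and has mean at least $t/6$.  The
  replacement raises $\Phi_n$ by at least
  \[
    Z = \sum_x b_x\, w_{e(x)}\, |U'_x - U_x| ,
  \]
  where $b_x = G(0,x)$ on $\Lambda$ and $b_x = cn^{2-d}$ on
  $\Gamma_n$.  In both cases $\sum b_x \asymp n^2$.  Thus $Z \leq
  CMn^\zeta$ and $\bbE Z \geq cMn^\zeta$.  It follows that $\bbP(Z
  \geq c_1Mn^\zeta) \geq c_1$, with $c_1$ independent of $M$.

  By tightness we can fix $M$ so that the modified $\Phi_n$ is at
  least $kn^\zeta$ with probability at least $c_1/2$.  The density of
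  $(T,U')$ with respect to $(T,U)$ has second moment
  \[
    \Bigl(\frac{(1+t)^2}{1+2t}\Bigr)^{n^d} \leq e^{M^2}.
  \]
  The Cauchy-Schwarz inequality gives the claim with $c_k =
  c_1^2e^{-M^2}/4$.
\end{proof}

\begin{proof}[Theorem \ref{thm:main}]
  \emph{Upper bound.}  By monotonicity assume $0<\eps \leq 1$.  Let
  $r$ be an integer with $\eps r^{d/2} \geq C_0$, a large constant.
  Put
  \[
    q(x) = \frac{\eps\|x\|^2}{6\kappa}, \qquad
    \beta_n = \frac{\eps n^2}{6\kappa}, \qquad \Psi = 2(\beta_r + q).
  \]
  For $n \geq r$ we then have $\beta_n \geq 100$ and $h_n \leq h_c +
  \eps/3$.

  Split $\Z^d$ into the ball $\|x\| \leq r$, to which we assign $n=r$,
  and the shells $n/2 < \|x\| \leq n$ with $n = 2r,4r,\dots$.  In each
  piece choose boundedly many centers $y$ such that every point of the
  piece is within Euclidean distance $n/10$ of one of them.  For each
  center apply Lemma \ref{lem:compare} with
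  \[
    \psi = \Psi + q(\cdot - y)
  \]
  and a cube $B$ of side $n$ containing $\{\|x-y\| \leq n/3\}$.  Let
  $\mathcal{G}$ be the event that $u^0 \leq \beta_r + q$ everywhere,
  and that each of the resulting fields has $\max|\phi| \leq
  \min(\frac1{100},\kappa)\beta_n$.  By \eqref{eqn:initial} and
  Theorem \ref{thm:sup}, for large $p$,
  \[
    \bbP(\mathcal{G}^c) \leq C_p r^d\beta_r^{-p}
    + C_p\sum_n (n^\zeta/\beta_n)^p \leq C_p(\eps r^{d/2})^{-p}.
  \]

  We claim that on $\mathcal{G}$, $u^\Lambda \leq \Psi$ for every
  finite $\Lambda$.  Otherwise $u^\Lambda - \Psi$ has a positive
  maximum $\Theta$ at some $x_0$.  Take the center $y$ associated with
  $x_0$, and set
  \[
    v = \psi + \phi + \lceil \Theta - \beta_n/20 \rceil .
  \]
  Then $v \equiv \alpha$ on $B$, and $v$ has the following properties.
  \begin{itemize}
  \item By Lemma \ref{lem:compare}(i), $\cL v \leq \eps/2 + h_n +
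    \eps/6 \leq h$ everywhere.
  \item Outside $B$, $v - u^\Lambda \geq (\frac19 - \frac1{100} -
    \frac1{20})\beta_n > 0$.
  \item At $x_0$, $v - u^\Lambda \leq (\frac1{100} + \frac1{100} -
    \frac1{20})\beta_n + 1 < 0$.
  \item Everywhere, $v - u^0 \geq \beta_r + q + q(\cdot - y) -
    \frac{6}{100}\beta_n > 0$.  This is clear for $n=r$.  Otherwise $q
    + q(\cdot - y) \geq q(y)/2 \geq \beta_n/8$.
  \end{itemize}
  Hence $\min(u^\Lambda,v)$ is a configuration above $u^0$, stable on
  $\Lambda$, and smaller than $u^\Lambda$ at $x_0$.  This contradicts
  Lemma \ref{lem:nopassing}.

  We conclude that $\bbP(u^F_0 > 2\beta_r) \leq C_p(\eps
  r^{d/2})^{-p}$.  Taking $r = \lceil\sqrt{t}\,\xi\rceil$ for large
  $t$, and noting that $\eps\xi^2 = \xi^\zeta$, gives
  \[
    \bbP(u^F_0 > Ct\,\xi^\zeta) \leq C_p\, t^{-pd/4}.
  \]
  The same bound holds at every site.  Stability passes to the limit
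  by monotone convergence, which proves (ii).

  \emph{Lower bound.}  Let $\Lambda = [-L,L]^d$, $n = 2L+1$ and $h' =
  h_c + 2L^{-d/2}$.  Let $v^L$ be the least function that is congruent
  to $\alpha$ on $\Lambda$, equals $-L^\zeta$ outside $\Lambda$, and
  is stable on $\Lambda$ at level $h'$.  By Lemma \ref{lem:uniform},
  on $\Lambda$ we have $v^L = -L^\zeta + G(\sigma - h')$ with $\sigma$
  uniform on $\cS$.

  Fix $k$, and apply Lemma \ref{lem:compare} with $B_0 = B = \Lambda$
  and $\psi = -(k + C)n^{\zeta-2}\chi_\Lambda$.  For a suitable
  constant $C$, on the event $\max|\phi| \leq kn^\zeta$ the conclusion
  of part (ii) would contradict the stability of $v^L$.  Its
  hypothesis must fail, so
  \[
    v^L_0 > \psi_0 + \phi_0 - L^\zeta - \max|\phi| - 1
    \geq -C(1+k)L^\zeta .
  \]
  By Theorem \ref{thm:sup}, the negative part of $L^{-\zeta}v^L_0$ is
  tight.  Lemma \ref{lem:tilt} now gives, for large $L$,
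  \begin{equation}\label{eqn:bump}
    \bbP(v^L_0 \geq 2L^\zeta) \geq c .
  \end{equation}

  Let $u$ be any configuration that is stable on $\Lambda$ at level
  $h_c + L^{-d/2}$ and satisfies
  \begin{equation}\label{eqn:floor}
    u_x \geq -L^\zeta \ \text{ for } |x| \leq 2L, \qquad
    u_x \geq -|x|^2 \ \text{ for } |x|>2L .
  \end{equation}
  Replacing $u$ by $-L^\zeta$ outside $\Lambda$ raises $\cL u$ on
  $\Lambda$ by at most $Ce^{-cL}$.  So for large $L$ we have $u_0 \geq
  v^L_0$.

  By \eqref{eqn:initial}, with probability tending to one, $u^0$
  satisfies \eqref{eqn:floor} and $u^0_0 \leq L^\zeta$.  Then
  $u^\Lambda \geq u^0$ satisfies \eqref{eqn:floor} too.  Therefore
  \begin{equation}\label{eqn:lower}
    \bbP(u^\Lambda_0 - u^0_0 \geq L^\zeta) \geq c
    \qquad \text{for large $L$ with } \eps \leq L^{-d/2}.
  \end{equation}
  Taking $L = \lfloor\xi\rfloor$ proves (iii).

  \emph{Sliding.}  Let $\mathcal{A}$ be the event that some
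  configuration $u$, stable everywhere at level $h_c$, has $\inf_x
  (u_x + |x|^{1/4}) > -\infty$.  Such a $u$ satisfies
  \eqref{eqn:floor} for all large $L$, since $\zeta \geq \frac12$.  So
  on $\mathcal{A}$ the sequence $v^L_0$ is bounded above, and
  \eqref{eqn:bump} gives $\bbP(\mathcal{A})<1$.  The event is
  invariant under translations of $\alpha$, so $\bbP(\mathcal{A}) = 0$
  by ergodicity.

  By \eqref{eqn:initial} and the Borel-Cantelli lemma, $\inf_x (u^0_x
  + |x|^{1/4}) > -\infty$ almost surely.  If $u^F$ is finite at one
  site, the stability of $u^\Lambda$ there bounds it at the
  neighboring sites.  Then $u^F$ is finite and stable everywhere.  For
  $F \geq \Fth$ this would imply $\mathcal{A}$, which proves (i).
\end{proof}

\begin{proof}[Theorem \ref{thm:fss}]
  (i) The lower bound is \eqref{eqn:lower} for the box of radius
  $\lfloor\min(L,\xi)\rfloor$, together with monotonicity in the box.
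  For $L \geq \xi$ the upper bound is $P_L \leq P$.

  For $L<\xi$, let $\Lambda = [-L,L]^d$ and $\psi =
  L^{-d/2}\chi_\Lambda \geq 0$.  The phases $\alpha - \psi$ are again
  independent and uniform modulo one.  Round $u^0$ up to a
  configuration for these phases, and relax it in infinite volume at
  level $h_c + L^{-d/2}$, obtaining $u'$.  Then $u' + \psi \equiv
  \alpha$ lies above $u^0$ and is stable on $\Lambda$ at level $h_c$.
  Lemma \ref{lem:nopassing} and Theorem \ref{thm:main}(ii) give
  \[
    P_L \leq \bbE[u'_0 - u^0_0] + \psi_0 \leq CL^\zeta .
  \]

  (ii) Take $n=L$ and $\psi=0$ in Lemma \ref{lem:compare}, so that
  $\phi$ is itself a periodic configuration.  Write $h(L) = \frac12 -
  \Fth(L)/\lambda$.  Part (i) of that lemma bounds $h(L)$ from above.
  For any periodic configuration $u$, the proof of part (ii) applies
  on the torus to the set of minimizers of $u - \phi$.  Together these
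  give
  \[
    L^{-2}(\min\phi - 1) \leq h(L) - h_L \leq L^{-2}\max\phi .
  \]
  Theorem \ref{thm:sup} and Proposition \ref{prop:hc} yield the moment
  bound.  Lemma \ref{lem:tilt}, applied to $\min\phi$ and to
  $-\max\phi$ with $k$ large, yields the two lower bounds.
\end{proof}

\section{Conclusions and remaining questions}\label{sec:conclusion}

In dimensions up to three, the pinned phase of the piecewise parabolic
CDW model has the exponents of \cite{NM}.  They do not depend on the
pinning strength, on the truncation of the interaction, or on the
initial state within the class \eqref{eqn:initial}.  The last
restriction matters.  The threshold-to-threshold evolution of the toy
chain \cite{KM} has other exponents, and it starts from a state whose
roughness grows with the system.

The shape of the potential is the main assumption we have not removed.
Monotonicity and tilt symmetry hold for any periodic $V$, including
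the cosine.  We expect the arguments behind Section
\ref{sec:threshold} to adapt, given analogues of Theorem \ref{thm:sup}
and Lemma \ref{lem:tilt}.  Our proofs of those two statements rely on
spanning trees, and we know of no such representation for a smooth
potential.  Uniformity of the phases is likewise essential to Lemma
\ref{lem:uniform}.

We have determined the order of $P$ but not its amplitude.  It is
natural to ask whether $\xi^{-\zeta}u^F(\xi\,\cdot)$ converges, for
instance to the solution of an obstacle problem driven by white noise.
This would require the joint law of the fields $\phi$ for different
profiles $\psi$, whereas we use only their marginals.  The same
information might show that correlations of $u^F$ decay beyond $\xi$,
which would complement the finite-size definition used here.

Finally, $\zeta$ vanishes at $d=4$, where one expects logarithmic
growth of $P$.  Lemma \ref{lem:skeleton} uses the fact that in three
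dimensions a random walk readily hits any long path, so dimensions
four and higher need another argument.

\end{document}
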